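\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\im{\mathrm{i}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\K{\mathbb{K}}
\def\O{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\A{\mathcal{A}}
\def\one{\mathbf{1}}
\def\id{\mathrm{id}}
\def\GL{\mathrm{GL}}

\begin{document}

\title[Multisummability of WKB solutions]{On the multisummability of WKB solutions of linear ordinary differential equations with a large parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linear systems of ordinary differential equations of any rank whose coefficients are rational in the independent variable $z$ and in a large parameter $u$. The characteristic roots may coincide identically, and the turning points may be of any order and may move or merge as $u\to\infty$. We prove that the formal WKB solutions are multisummable with respect to $u$ in all but countably many directions, under an algebraic condition which excludes differences of exponents of the form $cu^k/(z-a)$ except at certain regular singular points. Multisummability is taken in a single direction, in a sense which extends the usual one and still determines the sum uniquely. We show that the condition cannot be omitted, and that it holds for $\psi^{(n)}=Q(z,u)\psi$ with an arbitrary polynomial $Q$.
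\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

We study linear systems
\begin{equation}\label{sys}
\frac{\d Y}{\d z}=A(z,u)Y
\end{equation}
of arbitrary rank $n$, where $u$ is a large complex parameter. The entries of $A$ are rational in $z$, with coefficients in the field $\K$ of convergent Puiseux series in $1/u$. This includes every scalar equation whose coefficients are rational in $z$ and $u$. The characteristic roots may coincide identically. The turning points and singular points may have any order, and may move, merge or escape to infinity as $u\to\infty$.

By the classical formal theory \cite[Ch.~II]{Wasow}, outside a finite set of values of $z$ there are distinct polynomials $\lambda_J(z,u)$ in some root $u^{1/p}$, without constant term, and formal solutions
\begin{equation}\label{wkb}
\exp\bigg(\int_{z_0}^z\lambda_J(t,u)\,\d t\bigg)\widehat K_J(z,u),\qquad \widehat K_J(z,u)=\sum_{m\ge m_0}\frac{K_{J,m}(z)}{u^{m/p}},
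\end{equation}
such that $\sum_J\widehat K_J(z_0,u)$ is the identity matrix $\one$. These data are unique. The columns of \eqref{wkb} are the WKB solutions normalised at $z_0$. If there is only one $\lambda_J$ the series converges, so we assume that there are at least two. We denote by $k_1$ the least degree in $u$ of a difference $\lambda_J-\lambda_{J'}$ with $J\ne J'$.

Exact WKB analysis, as developed since the work of Voros \cite{Voros}, rests on summing the divergent series $\widehat K_J$ in a canonical way. For Schr\"odinger-type equations, Borel summability away from Stokes curves was proved by Dunster, Lutz and Sch\"afke \cite{DLS}, Nemes \cite{Nemes21} and Nikolaev \cite{Nik23,Nik24}. For the general system \eqref{sys} there are two further obstacles.

The first is geometric. In rank three or more, crossing Stokes curves give birth to new ones \cite{BNR,AKT}, and the resulting network \cite{GMN,Kuwagaki} may be infinite. Nemes \cite{Nemes} proved Borel summability for higher-order equations with characteristic equation $\xi^n=f(z)$, and asked about general characteristic equations. His theorem, like that of Nikolaev \cite{Nik22} for nonlinear systems, concerns domains which avoid the turning points and which the relevant trajectories never leave. New Stokes curves play no part there.

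The second obstacle is that Borel summation ceases to be the right method. If two characteristic roots coincide identically, the differences $\lambda_J-\lambda_{J'}$ can have several degrees. Moving turning points produce exponentials of yet other orders, which are not visible in \eqref{wkb}. For formal solutions at an irregular singular point, the corresponding difficulty is resolved by the multisummability theorem \cite{BBRS,Braaksma,RS}. With respect to a parameter, multisummability is known for special classes of equations; see Balser and Mozo-Fern\'andez \cite{BM} and, more recently, \cite{KM}. Suzuki and Takei \cite{ST,Takei} raised the problem for the WKB solutions of equations with polynomial coefficients, and settled it for two examples by means of integral representations. Our aim is a general theorem which overcomes both obstacles.

We first specify the summation method. We cannot assume that the singular directions are isolated, so we need a definition which refers to one direction only. A \emph{direction} is a value $\phi\in\mathbb R$ of $\arg u$, and all functions are considered for large $|u|$. A function holomorphic in a sector about $\phi$ is of class $\O_k$ at $\phi$ if it is $O(\exp|u|^\kappa)$ in some such sector, with $\kappa<k$. It is of class $\m_k$ if it is $O(\exp(-\delta|u|^k))$ with $\delta>0$, and we put $\m_\infty=0$. A \emph{cochain} on a sector is a finite list of holomorphic functions on consecutive, slightly overlapping subsectors. Its \emph{jumps} are the differences of consecutive functions near the dividing rays.

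Fix a direction $\theta$, and put
\[
I_k=\Big[\theta-\frac{\pi}{2k},\theta+\frac{\pi}{2k}\Big],\qquad w=(u\e^{-\im\theta})^k .
\]
A \emph{$k$-germ} is a cochain on a sector containing $I_k$ in its interior, with components of class $\O_k$ and jumps of class $\m_k$, taken modulo cochains of class $\m_k$. A series in $u^{-1/p}$ of Gevrey order $1/k$ defines a $k$-germ, by truncated Laplace integrals of its Borel transform \cite{Balser}.

\begin{definition}\label{def}
Let $k<k'\le\infty$. A \emph{$(k,k')$-sum} of a $k$-germ $f$ is a cochain $g$ on a domain
\[
\Omega=\{u:\ \arg u\in I_k,\ \Re w>|u|^\kappa,\ |u|\text{ large}\},\qquad \kappa<k,
\]
with jumps of class $\m_{k'}$ along rays interior to $I_k$, such that:
\begin{enumerate}[(a)]
\item $g-f=O(\e^{-\delta\Re w})$ on $\Omega$ for some $\delta>0$;
\item for every $T>0$, the germ $f$ has a representative $f_T$ whose jumps are $O(\e^{-T|w|})$ and for which $g-f_T=O(\e^{-T|w|})$ on the ray $\arg u=\theta$.
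\end{enumerate}
For $k'<\infty$, such a sum is a $k'$-germ. Given $k_1<\dots<k_r<k_{r+1}=\infty$, a $k_j$-germ is \emph{summable} if it has a $(k_j,k_{j+1})$-sum which, for $j<r$, is again summable. A series of Gevrey order $1/k_1$ is \emph{$(k_1,\dots,k_r)$-summable in the direction $\theta$} if its $k_1$-germ is summable. The last of the successive sums is a holomorphic function, the \emph{sum} of the series.
\end{definition}

Property (b) plays the role of the analytic continuation of the Borel transform along the ray, and (a) that of the exponential bound. We show in Section \ref{sums} that the sum is determined by the series and by $\theta$, and that summation respects sums and products.

Our hypothesis concerns the exponents on all scales of $z$. A \emph{scale} is a coordinate $x_v=(z-a_v)u^{-\varrho_v}$ with $a_v\in\K$ and $\varrho_v\in\mathbb Q$; scales which differ by a bounded translation are counted once. A \emph{decomposition} consists of a finite set $\Sigma\subset\K$ containing $0$ and a finite set of scales with $a_v\in\Sigma$. The latter must include $z$ itself and every scale in which $\Sigma$ has two or more finite limit points as $u\to\infty$. Let $X_v$ be the $x_v$-plane punctured at the limit points of $\Sigma$, and let $X_0$ be the punctured $z$-plane. At each puncture of $X_v$, including $\infty$, we use a coordinate $x=((z-a)u^{-\varrho_v})^{\pm1}$, with $a\in\Sigma$, whose limit vanishes there. The puncture is the mouth of an annulus free from $\Sigma$. This is either an \emph{end} $0<|x|<\rho$, or a \emph{neck} $|u|^{-\ell}/\rho<|x|<\rho$ which leads to a puncture of another plane with coordinate $x'=u^{-\ell}/x$. Here $\rho$ is a small constant.

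The \emph{pieces} of the decomposition are the small discs in the $X_v$, the ends and the necks. On a disc with centre $x_0$ we put $s=x_v$, and on an annulus $s=\log x$. A function on a piece is \emph{regular} if it is a convergent power series in $(x_v-x_0,u^{-1/p})$, $(x^{1/p},u^{-1/p})$ or $(x^{1/p},x'^{1/p})$, respectively, for some $p$. It is a \emph{unit} if its constant term is non-zero. The \emph{monomials} are $u^l$ on a disc and $u^lx^m$ on an annulus, with rational exponents. A monomial \emph{dominates} its regular multiples.

A decomposition is \emph{adapted} if on each piece a substitution $Y=G\widetilde Y$, with $G^{\pm1}$ monomial multiples of regular matrices, brings \eqref{sys} to the form
\begin{equation}\label{form}
\frac{\d\widetilde Y}{\d s}=(\Lambda+B)\widetilde Y,\qquad \Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n),
\end{equation}
with the following properties. The matrix $B$ is regular, and $\Lambda$ is a monomial multiple of a regular matrix. Each $\lambda_{ij}=\lambda_i-\lambda_j$ is either zero or a unit times a monomial strictly dominating $1$. These monomials are totally ordered by domination.

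Every system \eqref{sys} has an adapted decomposition, which can be found by a finite algebraic procedure (Appendix \ref{appA}). The \emph{level} of a pair $(i,j)$ on $X_v$ is the degree in $u$ of $\lambda_{ij}$ at a fixed point of $X_v$, or $0$ if $\lambda_{ij}=0$. The levels on all the $X_v$ which are at least $k_1$ will be denoted by $k_1<\dots<k_r$.

\begin{condition}\label{cond}
There is an adapted decomposition with the following property. If the monomial of some $\lambda_{ij}$ on an annulus is $u^l$, with $l\ge k_1$ and no factor $x^m$, then the annulus is an end and none of the monomials on it strictly dominates $u^{k_1}$.
\end{condition}

We call such an end \emph{Fuchsian}; it surrounds a regular singular point with exponents of order $u^{k_1}$. Apart from this case, the condition forbids two exponents of \eqref{sys} to differ by about $cu^l/(z-a)$, with $l\ge k_1$, throughout an annulus. Our main result is the following.

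\begin{theorem}\label{thm1}
Suppose that Condition \ref{cond} holds. Fix $z_0\in X_0$, and let $z$ range over the universal cover of $X_0$.
\begin{enumerate}[(i)]
\item For every $z$, the series $\widehat K_J(z,u)$ are $(k_1,\dots,k_r)$-summable in all but countably many directions $\theta$.
\item For every $\theta$ outside a countable set, they are $(k_1,\dots,k_r)$-summable in the direction $\theta$ for all $z$ outside a countable union of real-analytic arcs.
\item Let $(z_1,\theta)$ lie outside the exceptional set of {\rm(i)} or {\rm(ii)}, and let $Y$ be the solution of \eqref{sys} whose value at $z_1$ is the sum of $\widehat K_J(z_1,u)$. Then
\[
Y(z,u)\sim\exp\bigg(\int_{z_1}^z\lambda_J(t,u)\,\d t\bigg)\widehat K_J(z,u)
\]
as $u\to\infty$ in a sector about $\theta$, uniformly for $z$ near $z_1$.
\end{enumerate}
\end{theorem}

\paragraph{\emph{Remarks.}}
\begin{enumerate}[(i)]\itemsep0.4em
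\item In the formulation of Malgrange and Ramis \cite{MR}, ordinary multisummability requires each successive sum to exist on a sector containing $I_k$ in its interior and to be congruent there to its predecessor modulo $\m_k$. Then (a) and (b) hold with $f_T=g$. A Borel sum whose Borel transform is analytic and of exponential growth in a half-strip, as in \cite{Nemes}, also satisfies Definition \ref{def}: truncate the Laplace integral at two distant points on either side of the ray. Our sum therefore agrees with the classical ones whenever they exist. The definition is weaker than they are, since $\Omega$ is slightly smaller than a half-plane in $w$. Such domains, and the Phragm\'en--Lindel\"of principle for cochains, are familiar from Ilyashenko's work \cite{Ilyashenko}; compare also the slower critical times of \'Ecalle \cite{Ecalle}.

\item Since $z$ may be reached from $z_0$ along a closed path, the theorem covers the formal monodromy of the WKB solutions, that is, the Voros symbols.

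\item Let $A=uA_0(z)+A_1(z)$, with $A\,\d z$ singular at infinity. Suppose that the discriminant of $A_0$ has only simple zeros away from the poles. Suppose also that at each pole the order of $A_0\,\d z$ is at least that of $A_1\,\d z$, and that its leading coefficient has distinct eigenvalues. Diagonalising $A_0$, and using the scales $u^{2/3}(z-a)$ and $u(z-a)$ at the other points $a\in\Sigma$, one sees that Condition \ref{cond} holds with the single level $1$. Nothing has to be assumed about the new Stokes curves.

\item The proof does not follow Stokes curves. We attach to each small sector of the $u$-plane finitely many functions built from exact solutions, and show that those of adjacent sectors are related by rational maps involving small exponentials. A nonlinear Birkhoff factorisation then produces the sums. That nonlinear gluing problems of this kind should govern WKB series, and the use of factorisations of graded automorphisms, are ideas of Kontsevich and Soibelman \cite{KS}. The passage from one level to the next is modelled on Ramis and Sibuya \cite{RS}.
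\end{enumerate}

Our second theorem gives a class of equations for which no hypothesis is needed, and shows that some hypothesis is needed in general.

\begin{theorem}\label{thm2}
\begin{enumerate}[(i)]
\item Let $n\ge2$, and let $Q(z,u)$ be any polynomial of positive degree in $u$. Then Condition \ref{cond}, and hence Theorem \ref{thm1}, holds for $\psi^{(n)}=Q(z,u)\psi$.
\item Let $z\ne0$ and $0<|\theta-\pi|<\pi/2$. The formal power series solution in $1/u$ of
\begin{equation}\label{gamma}
z\psi'+(u-z)\psi=1
\end{equation}
is not summable in the direction $\theta$ for any choice of levels. It is an entry of one of the $\widehat K_J$ for the system of rank two satisfied by $(\psi,1)$.
\end{enumerate}
\end{theorem}

Section \ref{sums} contains the general properties of the sums. The proof of Theorem \ref{thm1} then has three steps. In Section \ref{frames} we construct exact local solutions and continue their asymptotic data in $\arg u$. In Section \ref{charts} we derive the rational transition formulae, and in Section \ref{construct} we construct the sums. Theorem \ref{thm2} is proved in Section \ref{appl}, and Section \ref{disc} lists what remains open. Two algebraic results are deferred to the appendices.

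\section{Basic properties of the sums}\label{sums}

In this section we show that the sums are unique and that summability survives analytic operations, even when these are given by different formulae in different directions. We fix $k_1<\dots<k_r$. The letter $k$ denotes one of these levels and $k'$ the next one.

\begin{proposition}\label{prop:sums}
\begin{enumerate}[(i)]
\item A $(k,k')$-sum is unique modulo $\m_{k'}$ in the directions interior to $I_k$.
\item The summable $k$-germs form an algebra, on which each of the successive summations is a homomorphism. It contains the functions which are holomorphic and of class $\O_k$ near $I_k$, and these are their own sums.
\item Let $y$ be a vector of summable $k$-germs and $f$ a $k$-germ. Suppose that $I_k$ is divided into finitely many closed intervals, and that $f\equiv\Psi_\nu(y(u),u)$ modulo $\m_k$ near the $\nu$th one. Here $\Psi_\nu(\eta,u)$ is holomorphic and bounded by $\exp|u|^\kappa$ on the tube $|\eta-y(u)|<\exp(-|u|^\kappa)$, for some $\kappa<k$. Suppose that near each division point
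\[
|\Psi_\nu(\eta,u)-\Psi_{\nu-1}(\eta,u)|\le\exp(|u|^\kappa)\max_a|\varpi_a(\eta,u)|
\]
on this tube. The $\varpi_a$ are to be finitely many polynomials in $\eta$, with coefficients holomorphic and of class $\O_k$ near $I_k$, such that $\varpi_a(y(u),u)$ is of class $\m_k$ at the division point. Then $f$ is summable.
\end{enumerate}
\end{proposition}

A cochain near $I_k$ with jumps of class $\m_{k'}$ is its own $(k,k')$-sum. Hence further levels can be inserted without changing the sum of a series, and by (i) the sum does not depend on the list of levels. We prove the proposition by means of two lemmas.

\begin{lemma}\label{watson}
Let $k>0$ be arbitrary, and let $f$ be a cochain on an open sector, with components of class $\O_k$ and jumps $O(\exp(-T|u|^k))$, where $T>0$.
\begin{enumerate}[(i)]
\item If $f$ is of class $\m_k$ in one direction, then it is so in every direction of the sector.
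\item If, moreover, the sector contains $I_k$, then $\log|f|\le-T\Re w+o(|w|)$ in the directions interior to $I_k$, locally uniformly.
\item Near any closed subsector of opening less than $\pi/k$, every such cochain is congruent modulo $\m_k$ to a holomorphic function.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(\phi)$ be the larger of $-T$ and $\limsup_{t\to\infty}t^{-k}\log|f(t\e^{\im\phi})|$. This does not depend on the component used. By the standard properties of the indicator \cite[Ch.~I]{Levin}, $h$ is continuous and non-positive, $\log|f|\le(h+o(1))|u|^k$ locally uniformly, and $h$ is $k$-trigonometrically convex wherever $h>-T$. Convexity shows that the closed set $\{h=0\}$ is open, which gives (i).

For (ii), suppose that $h(\phi_1)>-T\cos k(\phi_1-\theta)$ at an interior point $\phi_1$. Let $h_1$ be a supporting sinusoid of $h$ at $\phi_1$. The sinusoid $h_1+T\cos k(\phi-\theta)$ is positive on an open interval of length $\pi/k$ containing $\phi_1$, and this interval reaches an endpoint of $I_k$. On it $h_1>-T$, so the inequality $h\ge h_1$ persists up to that endpoint. There it gives $h\ge0$, contrary to (i).

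For (iii), multiply $f$ by $\exp(\delta(u\e^{-\im\phi_0})^k)$, where $\phi_0$ bisects the subsector and $0<\delta<T$. The Cauchy integrals of the new jumps along the dividing rays form a bounded cochain with the same jumps. Subtract it, and divide by the exponential again.
\end{proof}

\begin{lemma}\label{pl}
A $(k,k')$-sum $g$ of the zero germ is of class $\m_{k'}$ in the directions interior to $I_k$.
\end{lemma}

\begin{proof}
By (a), $g$ is bounded. By (b) and Lemma \ref{watson}(ii), it is $O(\e^{-T|w|})$ on the ray $\arg u=\theta$ for every $T$. Put $w=\zeta+\zeta^\sigma$ with $\max(0,\kappa/k)<\sigma<1$. For large $R$, the half-plane $\Re\zeta\ge R-1$ is mapped into $\Omega$. Let $b=k'/(k'-k)$, with $b=1$ if $k'=\infty$.

For $T\ge1$, the jumps of $\e^{T\zeta}g$ and their integrals along the dividing rays are $O(\exp CT^b)$, with constants independent of $T$. The same bound holds for their Cauchy integrals in $\Re\zeta\ge R$. Subtracting these integrals, we obtain a holomorphic function of exponential type. It is bounded on the real axis and is $O(\exp CT^b)$ on $\Re\zeta=R$. The Phragm\'en--Lindel\"of theorem, applied first in two quadrants and then in the half-plane, yields
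\[
g=O(\exp(CT^b-T\Re\zeta)).
\]
If $k'=\infty$, let $T\to\infty$. Otherwise take $T$ to be a small multiple of $(\Re\zeta)^{k'/k-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sums}]
Part (i) is Lemma \ref{pl}. Part (ii) follows from the definition, since a factor of class $\O_k$ is absorbed in (a) by decreasing $\Omega$ and in (b) by increasing $T$.

In (iii), each $\varpi_a(y,u)$ is the zero germ by Lemma \ref{watson}(i). Let $y_1$ be the $(k,k')$-sum of $y$. By (a), it lies in the tube of half the width once $\Omega$ is decreased. On that tube the $\Psi_\nu$ have Lipschitz constants $O(\exp2|u|^\kappa)$. By (i) and (ii), $\varpi_a(y_1,u)$ is of class $\m_{k'}$ at the division points. Thus the cochain $g=\Psi_\nu(y_1,u)$ has jumps of class $\m_{k'}$ and satisfies (a).

For (b), take $f_T=\Psi_\nu(y_{T'},u)$ with $T'$ large compared with $T$. The jumps at the division points are controlled by Lemma \ref{watson}(ii), applied to $\varpi_a(y_{T'},u)$, because these points are interior to $I_k$ and do not depend on $T'$. Finally, $g$ and $y_1$ satisfy the hypotheses of (iii) at the level $k'$, so the argument can be repeated.
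\end{proof}

\section{Local solutions and their continuation}\label{frames}

The purpose of this section is to construct exact solutions on simple domains, for $u$ in a narrow sector, and to approximate their values by functions defined on the whole of $I_k$.

From now on Condition \ref{cond} is in force, and $p$ is a common denominator of all the exponents which occur. For a level $k$ we put $\kappa=k-1/(2p)$, and we call functions of class $\m_\kappa$ \emph{negligible}. We write $\A$ for the ring of functions which are holomorphic and of class $\O_\kappa$ on a sector containing $I_k$ in its interior. A \emph{point} is a point of some $X_v$, that is, a fixed value of $x_v$. Sets drawn in an annulus are transferred to $X_v$ by the limit of the coordinate $x$.

A pair $(i,j)$ is \emph{active} on a piece if its level is at least $k_1$ on a plane met by the piece, or if the piece is an end and the monomial of $\lambda_{ij}$ has $m<0$. The inactive pairs form an equivalence relation, whose classes we call \emph{blocks}. They satisfy $\lambda_{ij}=O(|u|^{k_1-1/p})$ on the piece.

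Let $\phi_0$ be a direction. A non-zero $d\in\mathbb C$ is \emph{progressive} on a set if $|\Re(\lambda_{ij}d)|\ge c|\lambda_{ij}d|$ there, with $c>0$ fixed, for all active pairs and all $\arg u$ near $\phi_0$. We use three kinds of closed sets in the $s$-plane, called \emph{patches} at $\phi_0$.
\begin{enumerate}[(i)]\itemsep0.4em
\item A \emph{cell} is a parallelogram in a disc, on which both edge vectors are progressive. Its diameter is kept small compared with its distance from the punctures.

\item On a neck or a non-Fuchsian end, an active pair has $\lambda_{ij}\sim c_{ij}u^lx^m$ with $m\ne0$, by Condition \ref{cond}. Call $\vartheta$ a \emph{Stokes angle} if $\Re(c_{ij}\e^{\im(l\phi_0+m\vartheta)})=0$ for an active pair. Fix $\beta>0$ with $4\beta|m|n^2<\pi$ for all these $m$. A \emph{strip} is a band $\vartheta_1\le\Im s\le\vartheta_2$, of width between $2\beta$ and $3\beta$, cut off near each mouth parallel to a non-real vector $d$. We require $d$ to be progressive on the strip, and $1$ to be progressive on its long sides. This can be arranged whenever $\vartheta_1$ and $\vartheta_2$ are not Stokes angles, by cutting deep inside the annulus. We cut so deep that the active $|\lambda_{ij}|$ are as large as Lemma \ref{basic} requires.

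In a neck, a strip has two \emph{parts}, which are fixed subsets of the two adjacent planes. They rotate relative to each other as $\arg u$ varies, and we join them by a slightly slanted middle third. We allow any relative rotation which is less than $\beta/2$ and carries no long side across a Stokes angle. All other patches have one part.

\item On a Fuchsian end, an active pair has $\lambda_{ij}\sim\rho_{ij}u^{k_1}$. We assume that $\Re(\rho_{ij}\e^{\im k_1\theta})\ne0$. Consider the vectors $d$ with $\Re d<0$ for which every $\Re(\rho_{ij}\e^{\im k_1\phi_0}d)$ has the sign of $-\Re(\rho_{ij}\e^{\im k_1\theta})$. They form an open convex cone, which is non-empty for $\phi_0\in I_{k_1}$ (look near $d=-\e^{\im k_1(\theta-\phi_0)}$). A \emph{wedge} is a sector of positive opening, with its vertex far to the left, whose directions lie in this cone.
\end{enumerate}
All these requirements are open, so a patch can be slightly enlarged.

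Put $W=\int\Lambda\,\d s$ and $W_{ij}=W_i-W_j$. For an active pair, each point of a patch is the start of an \emph{ascending path}, along which $\Re W_{ij}$ increases at a rate comparable with $|\lambda_{ij}|$. In a cell or strip, one moves parallel to an edge as far as a side and then along that side. In a wedge, one moves along a straight line. All these paths lead to the same corner $x_{ij}$, or else they go to infinity in an end, in which case we write $x_{ij}=\infty$. For an inactive pair, $x_{ij}$ denotes any corner.

A \emph{$k$-frame} on a patch $U$ is a matrix $P$, holomorphic for $\arg u$ near $\phi_0$, such that $P\e^W$ is a fundamental solution of \eqref{sys} and $P(x)\in\GL_n(\O_\kappa)$ at every point $x$ of $U$. In an end we also require
\begin{equation}\label{growth}
\log\|P^{\pm1}\|\le C|u|^{k_1-1/p}|s|+O_u(1)\qquad(s\to\infty\text{ in }U).
\end{equation}
The formal exponents are unique, so the forms $\Lambda\,\d s$ of two overlapping pieces agree up to a permutation and terms bounded in $u$. A change of piece therefore multiplies $P(x)$ by a permutation matrix and a diagonal matrix in $\GL_n(\A)$. We make such changes without comment.

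\begin{proposition}\label{prop:frames}
Every patch $U$ at a direction $\phi_0\in I_k$ has a $k$-frame $P$ such that, for every point $x$ of $U$, the matrix $P(x)$ differs negligibly from some $R_U(x)\in\GL_n(\A)$.
\end{proposition}

By Lemma \ref{watson}(i), the difference is then negligible in every direction of $I_k$ at which $P$ is defined. The proof requires two lemmas. The first is the classical block diagonalisation along progressive paths (cf.\ \cite{Wasow}).

\begin{lemma}\label{basic}
Every patch has a $k_1$-frame $P=G(\one+\Xi)H$, with $H$ block-diagonal and $\|\Xi\|\le\frac12$. On cells and wedges $\Xi=o(1)$ as $u\to\infty$. Moreover, $\log\|H^{\pm1}\|$ is at most $C|u|^{k_1-1/p}$ times the distance from a fixed corner.
\end{lemma}

\begin{proof}
We work on a slightly larger patch, so that the difference between $x$ and its limit is immaterial. Let $\Xi$ have zero diagonal blocks, and let $B_0$ be the block-diagonal part of $B(\one+\Xi)$. Then $(\one+\Xi)H\e^W$ solves \eqref{form} if
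\[
\Xi'=[\Lambda,\Xi]+B(\one+\Xi)-(\one+\Xi)B_0,\qquad H'=[\Lambda,H]+B_0H .
\]
We replace the first equation by
\[
\Xi_{ij}(s)=\int_{x_{ij}}^s\e^{W_{ij}(s)-W_{ij}(t)}\big(B(\one+\Xi)-(\one+\Xi)B_0\big)_{ij}(t)\,\d t .
\]
Along an ascending path, the integral of the modulus of the exponential is $O(1/\inf|\lambda_{ij}|)$. The right-hand side is therefore a contraction, and its fixed point has this order of magnitude. The iterates are holomorphic in $(s,u)$ by Cauchy's theorem, and so is their limit. Solve the second equation with $H=\one$ at a corner. Only inactive differences occur in $[\Lambda,H]$, so Gronwall's inequality gives the bound for $H^{\pm1}$. Since a neck has length $O(\log|u|)$, the matrix $P$ is a $k_1$-frame.
\end{proof}

We call these frames \emph{basic}. They are $k$-frames for every level $k$. If $P$ and $Q$ are frames on intersecting patches, then $g=Q^{-1}P$ is $\e^W\gamma\e^{-W}$ with $\gamma$ independent of $s$. Thus
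\begin{equation}\label{trans}
g_{ij}(x)=E_{ij}(x,x_1)\,g_{ij}(x_1),\qquad E_{ij}(x,x_1)=\exp\big(W_{ij}(x)-W_{ij}(x_1)\big).
\end{equation}
An active pair is \emph{forbidden} for two strips in an end if $\Re W_{ij}\to+\infty$ along a common horizontal ray at a non-Stokes angle. It is forbidden for two wedges in an end if $x_{ij}=\infty$, a condition which is the same for all wedges. In other cases no pair is forbidden. The matrices which vanish at the forbidden pairs form an algebra, because $W_{ij}=W_{ih}+W_{hj}$.

\begin{lemma}\label{exps}
\begin{enumerate}[(i)]
\item Let $x\ne x_1$ be points of a patch, and let $l$ be the larger of the levels of $(i,j)$ at these points. If $l<k$, then $E_{ij}(x,x_1)$ is a unit of $\A$. If $l\ge k$, then
\begin{equation}\label{omega}
E_{ij}(x,x_1)=\exp\big(-\omega u^l+O(|u|^{l-1/p}\log|u|)\big),\qquad\omega\ne0,
\end{equation}
on every sector of finite opening.
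\item For two $k$-frames, $g_{ij}(x)\in\m_l$ at each point $x$ interior to both patches at which the level $l$ of the pair is at least $k$.
\item For two $k$-frames, $g_{ij}=0$ if the pair is forbidden.
\end{enumerate}
\end{lemma}

\begin{proof}
Termwise integration shows that $W_{ij}(x)-W_{ij}(x_1)\in\K+\K\log u$, with degrees at most $l$. A logarithm occurs only across a neck, and its coefficient has degree at most the smaller of the two levels. For an active pair these two levels differ, since $m\ne0$.

For $l\ge k$, the number $\omega$ is the integral of the leading coefficient of $\lambda_{ij}$ along a segment or, across a neck, along a horizontal ray to the puncture. This coefficient takes values in an open half-plane, because some vector is progressive on the whole patch. Hence $\omega\ne0$, which proves (i).

For (ii), apply \eqref{trans} with a nearby point $x_1$ on an ascending path. For two strips, (iii) follows from \eqref{trans}, since $\Re W_{ij}$ outgrows the bound \eqref{growth} along the common ray. Two wedges can each be compared in the same way with a third one whose directions include those of both.
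\end{proof}

Let $\mathcal G_U$ be the algebra of matrices $g$ which satisfy \eqref{trans} on $U$, with $g_{ij}=0$ if $x_{ij}=\infty$ and $g_{ij}(x_{ij})\in\O_\kappa$ otherwise. It is a free $\O_\kappa$-module with the coordinates $g_{ij}(x_{ij})$. Since $E_{ij}(x,x_{ij})\in\O_\kappa$ for all points $x$ of $U$, the $k$-frames on $U$ are exactly the products of one of them with the units of $\mathcal G_U$.

\begin{proof}[Proof of Proposition \ref{prop:frames}]
Let $\mathcal Q$ be the sheaf $\O_\kappa/\m_k$ on the line of directions. It suffices to find $P$ such that the class of each $P(x)$ extends to an invertible matrix of sections of $\mathcal Q$ near $I_k$. Indeed, $I_k$ is shorter than $\pi/\kappa$, so Lemma \ref{watson}(iii), with $\kappa$ in place of $k$, approximates this matrix and its inverse by matrices over $\A$. The product of the approximations is $\one$ plus a negligible matrix, so they are invertible over $\A$.

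\emph{The planes $X_v$.} Group the indices into \emph{$k$-blocks}, the classes of the relation of having level less than $k$. By Lemma \ref{exps}(ii), near a point $x_0$ the $k$-frames are unique modulo $\m_k$, up to a factor \eqref{trans} which is diagonal for the $k$-blocks. For a basic frame on a cell, the $k$-block-diagonal part of $G^{-1}P$ at $x_0$ is invertible over $\O_\kappa$, since $\Xi=o(1)$. In each direction there is thus exactly one class of frames for which this part is $\one$. These classes fit together as the direction varies, and they continue uniquely along paths in $X_v$. We obtain matrices $\widehat P_v(x)\in\GL_n(\mathcal Q(\mathbb R))$, for $x$ in the universal cover of $X_v$. Inside its patch, every $k$-frame is congruent to $\widehat P_v$ times a $k$-block-diagonal factor. Removing this factor on a slightly larger patch proves the proposition for cells, and for wedges when $k=k_1$.

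\emph{Wedges, with $k>k_1$.} Order the blocks so that the forbidden pairs lie below the diagonal. By Lemma \ref{exps}(iii), the initial block columns of all frames on wedges span the same flag of solutions. Choose a point $x_0$ which is the vertex of a wedge at every direction of $I_{k_1}$. For a basic frame, $(\one+\Xi)H$ at $x_0$ is the product of a bounded unipotent lower block-triangular matrix $L$ and an upper block-triangular matrix. As $L$ depends only on the flag, it is holomorphic near $I_{k_1}$. Let $Y$ be the solution equal to $GL$ at $x_0$, and let $W(x_0)=0$. At every point, $Y\e^{-W}$ and its inverse are $O(\exp C|u|^{k_1})$ near $I_{k_1}$. Since $Y$ is adapted to the flag, $Y\e^{-W}$ is a $k$-frame on $U$ with values in $\GL_n(\A)$.

\emph{Strips in a neck.} The monomials are totally ordered. We can therefore name the adjacent planes $X_v$ and $X_{v'}$ so that every $k$-block of $X_v$ lies in a $k$-block of $X_{v'}$. Let $W$ vanish at a point of $X_{v'}$. In any direction, any strip has a $k$-frame which is congruent to $\widehat P_v$ inside its part in $X_v$. Inside the other part this frame is congruent to $\widehat P_{v'}\e^WS\e^{-W}$, where $S\in\GL_n(\mathcal Q)$ is independent of $s$ and diagonal for the $k$-blocks of $X_{v'}$.

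Within one such block, write $i\prec j$ at $(\phi,\vartheta)$ if $i$ and $j$ lie in different $k$-blocks of $X_v$ and
\begin{equation}\label{order}
\Re\big(c_{ij}\e^{\im(l\phi+m\vartheta)}/m\big)<0 .
\end{equation}
Let $S$ and $S_1$ come from two strips which, for $\arg u=\phi$, both have the angle $\vartheta$ in their interior. Then $S^{-1}S_1$ is the class of the matrix $\gamma$ relating the two frames. Its diagonal blocks for $X_v$ are identity matrices. If $i$ and $j$ lie in different $k$-blocks of $X_v$ and $i\not\prec j$, the strips share a point of $X_v$ at which $\Re W_{ij}\ge\delta|u|^k$, and so $\gamma_{ij}\in\m_k$. Hence $S^{-1}S_1-\one$ is supported on the pairs $i\prec j$.

Now let $S$ belong to a strip slightly larger than $U$. Proposition \ref{stokes} gives $S^*\in\GL_n(\mathcal Q(\mathbb R))$ such that, at $\phi_0$, the matrix $S^{-1}S^*-\one$ is supported on the pairs with $i\prec j$ across the whole strip. For these pairs $x_{ij}$ lies in $X_{v'}$, so $\e^WS^{-1}S^*\e^{-W}$ lifts to a unipotent unit of the algebra $\mathcal G$ of the strip. Multiplying by it, we obtain a frame congruent to $\widehat P_v$ on one part of $U$ and to $\widehat P_{v'}\e^WS^*\e^{-W}$ on the other. Both matrices extend to all directions.

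\emph{Strips in an end.} Let $X_{v'}$ be the adjacent plane. For this step only, introduce the plane $X_v$ with coordinate $u^Nx$, where $N$ is so large that all active pairs have level at least $k$ there. Its discs inherit the form \eqref{form} from the end, and the basic frames have values in $\GL_n(\O_\kappa)$ at its points. The preceding argument now applies. The modifications involve only inactive pairs and pairs with $x_{ij}\ne\infty$, so they preserve \eqref{growth}.
\end{proof}

\section{Rational transition formulae}\label{charts}

In this section we describe the solutions, for $u$ in a narrow sector, by finitely many functions, and compare the descriptions in adjacent sectors. The level $k$ is fixed.

A point is \emph{well covered} by a patch if it is an interior point and, in the case of a strip, lies at angular distance more than $\beta$ from the long sides. A \emph{chart} at $\phi_0\in I_k$ consists of finitely many patches at $\phi_0$ which well cover all points of all the $X_v$, and an open interval about $\phi_0$ on which the patches and their frames from Proposition \ref{prop:frames} are defined. In an annulus, covering and intersection are understood in the $s$-plane. Each strip or wedge comes with its translates by $2\pi\im p\mathbb Z$, which carry the same frame, and each cell comes with all its lifts. Charts exist, because finitely many strips and wedges well cover neighbourhoods of the punctures and the rest of each $X_v$ is compact.

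By compactness, we can divide $I_k$ at rational directions $\phi_1<\dots<\phi_N$ into closed intervals $\Delta_0,\dots,\Delta_N$, each contained in the interval of a chart. We next choose a finite set of \emph{marked points}, which may be required to contain any given finite set. For this purpose, cut off all wedges at an integral value of $\Re s$ so far to the left that it lies beyond all cells and all the given points. An \emph{overlap} is the intersection of a patch $U$ with a patch $V$, where one belongs to the chart of $\Delta_{\nu-1}$ and the other to the chart of $\Delta_\nu$. We mark:
\begin{enumerate}[(1)]
\item all corners;
\item in each part of $U$, one point of each non-empty set $U\cap V\cap V'$, where $V$ and $V'$ are patches, possibly equal, of a neighbouring chart;
\item in each part of each overlap, and for each pair of level $l\ge k$ there, one point at which the function
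\[
h_{ij}(x)=\lim_{u\to\infty,\ \arg u=\phi_\nu}|u|^{-l}\Re\big(W_{ij}(x)-W_{ij}(x_0)\big)
\]
attains its maximum, if there is such a point. Here $x_0$ is any point of the part.
\end{enumerate}

For each patch $U$, let $P^0$ be the frame of Proposition \ref{prop:frames}. We replace it by the frame $P_U=P^0g$, with $g\in\mathcal G_U$, which satisfies
\begin{equation}\label{norm}
\big(R_U^{-1}P_U\big)_{ij}(x_{ij})=\delta_{ij}\qquad\text{whenever }x_{ij}\ne\infty .
\end{equation}
In the coordinates $g_{ij}(x_{ij})$, this is a linear system whose matrix differs negligibly from the identity. It has a unique solution, and $g-\one$ is negligible. Let $c_\nu(u)$ be the vector formed by the entries of $R_U(x)^{-1}P_U(x)-\one$, for all patches $U$ of the chart of $\Delta_\nu$ and all marked points $x$ of $U$. It is holomorphic and negligible near $\Delta_\nu$.

Call a map \emph{admissible} if its components have the form $N_0/(1+N_1)$, where $N_0$ and $N_1$ are polynomials with coefficients in $\A$ whose constant terms are negligible on $I_k$. Differences and composites of admissible maps are admissible.

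\begin{proposition}\label{prop:charts}
After an arbitrarily small displacement of the $\phi_\nu$, there are admissible maps $\Phi_\nu^\pm$ such that, near $\phi_\nu$,
\begin{equation}\label{glue}
c_\nu\equiv\Phi_\nu^+(c_{\nu-1},q),\qquad c_{\nu-1}\equiv\Phi_\nu^-(c_\nu,q)\pmod{\m_{k'}}.
\end{equation}
Here $q$ is a finite list of exponentials $\exp(-\omega u^k)$ which decay at $\phi_\nu$, the numbers $\omega$ being those of \eqref{omega} for pairs of marked points.
\end{proposition}

Fix $\nu$, a patch $U$ of one of the two charts, and a pair $(i,j)$. We say that $x_1$ is \emph{higher} than $x$ if $E_{ij}(x,x_1)\in\m_k$ at $\phi_\nu$, and \emph{as high as} $x$ if $E_{ij}(x,x_1)$ is a unit of $\A$. A \emph{step} leads from a marked point of $U$ to a marked point of the same overlap which is higher or as high.

\begin{lemma}\label{chains}
From every marked point of $U$, finitely many steps lead either to $x_{ij}$ or to an overlap for which $(i,j)$ is forbidden.
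\end{lemma}

\begin{proof}
Call a part of $U$ \emph{flat} if the level of the pair on it is less than $k$. A part is connected, so by (2) any two marked points of a flat part can be joined by steps. If $U$ is a strip in a neck and a strip $V$ well covers a point of $U$, then $U\cap V$ meets both parts, because the relative rotations are less than $\beta/2$.

Suppose first that all parts are flat. Then any two marked points can be joined. If $x_{ij}=\infty$, the pair is forbidden for an overlap with a wedge, or with a strip which well covers the remote points of the ascending long side. This proves the lemma in the flat case.

In the remaining cases it suffices to show that, unless we can finish at once, we can reach a higher marked point; for there are only finitely many marked points. We use the following observation. Let $U$ and $V$ be strips in a neck, and let the level be larger on $X_v$ than on the other plane, and at least $k$. Suppose that $\Re W_{ij}$ increases towards $X_v$ along a common ray at a non-Stokes angle. Then $h_{ij}$ exceeds its limit at the puncture somewhere on $U\cap V\cap X_v$. Its maximum is therefore attained, at a marked point which is higher than all points of the other part.

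If $x$ lies in a flat part containing $x_{ij}$, we can finish at once. If $x$ lies in a flat part and $x_{ij}$ in the other one, apply the observation to a strip $V$ which well covers the remote points of the long side through $x_{ij}$.

Finally, let $x\ne x_{ij}$ lie in a part which is not flat. Choose $V$ well covering $x$. We may assume that the pair is not forbidden for $U\cap V$. The ascending path from $x$ starts inside this overlap, so $x$ is not a maximum point of $h_{ij}$ on it. If the maximum on this part is attained, (3) supplies the step. Otherwise $U$ and $V$ are strips, and the supremum is approached at the puncture. In an end this would make the pair forbidden, so we are in a neck. If the level is smaller on the other plane, then $h_{ij}(x)$ is less than the finite limit at the puncture, and every marked point of the other part is higher than $x$. If it is larger, then $h_{ij}\to+\infty$ along some ray. The rotation carries no long side across a Stokes angle, so the observation applies on the other plane.
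\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:charts}]
Displace $\phi_\nu$ so that the finitely many steps remain steps, and so that none of the terms $\omega u^l$ belonging to pairs of marked points is imaginary at $\phi_\nu$. For each pair of indices, any two marked points of a patch are then comparable in height. Let $q$ list those $\exp(-\omega u^k)$ which decay at $\phi_\nu$.

The two relations are symmetric. Let $U$ be a patch of one chart, and let $c$ be the vector of the other. Let $\mathcal B$ be the ring of functions near $\phi_\nu$ which are congruent modulo $\m_{k'}$ to a quotient $N_0/(1+N_1)$, with $N_0,N_1\in\A[c,q]$ and $N_1$ negligible. Its negligible elements form an ideal $\mathfrak t$, and $1+\mathfrak t$ consists of units. By Lemma \ref{exps}(i), $E_{ij}(x,x_1)\in\mathcal B$ if $x_1$ is higher than $x$ or as high. Also $P_V(x)\in\GL_n(\mathcal B)$ at each marked point of a patch $V$ of the other chart.

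We first adjust $P_V$ on an overlap $U\cap V$. Let $g=P_V^{-1}P_U$. For each pair which is not forbidden, choose a highest marked point $x^*$ of the overlap, and put
\[
\widetilde g_{ij}(x)=E_{ij}(x,x^*)\big(P_V^{-1}R_U\big)_{ij}(x^*).
\]
For the forbidden pairs put $\widetilde g_{ij}=0$. At the marked points of the overlap, $\widetilde g$ has entries in $\mathcal B$, and it differs negligibly from $g$ by \eqref{trans}. Consequently $Q=P_V\widetilde g$ satisfies
\begin{equation}\label{close}
R_U(x)^{-1}Q(x)\equiv\one\pmod{\mathfrak t}.
\end{equation}
The matrix $Q^{-1}P_U=\widetilde g^{-1}g$ satisfies \eqref{trans} and vanishes at the forbidden pairs.

Let $\mathcal M$ be the $\mathcal B$-module generated by $1$ and the entries of $\xi(x)=R_U(x)^{-1}P_U(x)$ at the marked points of $U$. Put $\mathcal M_0=\mathcal B+\mathfrak t\mathcal M$. By \eqref{close}, $\xi(x)\equiv Q(x)^{-1}P_U(x)$ modulo $\mathfrak t\mathcal M$. For a step from $x$ to $x_1$ we therefore have
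\[
\xi_{ij}(x)\equiv E_{ij}(x,x_1)\,\xi_{ij}(x_1)\pmod{\mathfrak t\mathcal M}.
\]
Moreover, $\xi_{ij}(x)\in\mathfrak t\mathcal M$ on an overlap for which the pair is forbidden, and $\xi_{ij}(x_{ij})=\delta_{ij}$ by \eqref{norm}. Lemma \ref{chains} now shows that every $\xi_{ij}(x)$ lies in $\mathcal M_0$. Hence $\mathcal M=\mathcal B+\mathfrak t\mathcal M$, and Nakayama's lemma gives $\mathcal M=\mathcal B$.

Thus each entry of $\xi(x)-\one$ is congruent to some $N_0/(1+N_1)$. The entry, $N_1$, $c$ and $q$ are negligible at $\phi_\nu$, and hence so are the constant terms of $N_0$ and $N_1$. By Lemma \ref{watson}(i), these terms are negligible on all of $I_k$.
\end{proof}

\section{Constructing the sums}\label{construct}

We now construct the sums and complete the proof of Theorem \ref{thm1}. We begin with the exceptional set.

Since the requirements on patches are open, we can take all patches from a countable family which does not depend on $\theta$ or $z$. The directions $\phi_\nu$ used in the marking are rational, and the wedges are cut off at integers. Once the choices in (1)--(3) are fixed for each configuration, only countably many points are ever marked by these rules. Let $\mathscr P$ consist of these points, the point $z_0$ and a countable dense subset of $X_0$.

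Let $\Gamma_k(z)$ be the group generated by the numbers $\omega$ of \eqref{omega} with $l=k$, for points of $\mathscr P\cup\{z\}$ in a common patch. If $k=k_1$, we add the numbers $\im\rho_{ij}$ of the Fuchsian ends as generators. We call $(z,\theta)$ \emph{non-singular} if, for each level $k$,
\begin{equation}\label{nonsing}
\omega\e^{\im k\theta}\notin\mathbb R\qquad\text{for all }\omega\in\Gamma_k(z)\setminus\{0\}.
\end{equation}

\begin{proposition}\label{prop:main}
Let $(z,\theta)$ be non-singular, and let $k$ be a level. Let $U$ be a patch at $\phi_0\in I_k$, and let finitely many points $x$ of $U$ in $\mathscr P\cup\{z\}$ be given. Then $U$ has a $k$-frame $P$ such that, near $\phi_0$, the entries of the $P(x)^{\pm1}$ are congruent modulo $\m_k$ to summable $k$-germs.
\end{proposition}

Choose the charts of Section \ref{charts} so that $\phi_0$ is not a division point and its chart contains $U$, and mark the given points. We first combine the $c_\nu$ into one $k$-germ. Let $Z_{\mu\nu}$ be the composite of the maps $\Phi^\pm(\,\cdot\,,0)$ which lead from $\Delta_\nu$ to $\Delta_\mu$, with $Z_{\nu\nu}=\id$. Put
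\[
C_\nu=\big(Z_{\mu\nu}(c_\nu)\big)_{0\le\mu\le N}.
\]
Write $c=c_{\nu-1}$ and $c'=\Phi_\nu^+(c,q)$. By \eqref{glue}, the $\mu$th component of $C_\nu-C_{\nu-1}$ is congruent to
\begin{align*}
&Z_{\mu\nu}\big(\Phi_\nu^+(c,q)\big)-Z_{\mu\nu}\big(\Phi_\nu^+(c,0)\big)&&(\mu\ge\nu),\\
&Z_{\mu,\nu-1}\big(\Phi_\nu^-(c',0)\big)-Z_{\mu,\nu-1}\big(\Phi_\nu^-(c',q)\big)&&(\mu<\nu).
\end{align*}
Since $c$ is a component of $C_{\nu-1}$, we obtain near $\phi_\nu$
\begin{equation}\label{glue2}
C_\nu\equiv F_\nu(C_{\nu-1})=C_{\nu-1}+f_\nu(C_{\nu-1},q)\pmod{\m_{k'}},
\end{equation}
where $f_\nu$ is admissible and vanishes identically at $q=0$. In particular, the $C_\nu$ form a negligible cochain with jumps of class $\m_k$, and so define a $k$-germ $C$. If $c_{\nu-1}$ and $c_\nu$ are replaced by arbitrary negligible vectors, the same computation bounds the error in \eqref{glue2} by $\exp|u|^\kappa$ times the errors in \eqref{glue}.

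\begin{lemma}\label{birkhoff}
There are maps $\Theta_\nu(\eta,u)$ such that $\Theta_\nu\circ F_\nu=\Theta_{\nu-1}$ near $\phi_\nu$ and the cochain $g=\Theta_\nu(C_\nu(u),u)$ is a $(k,k')$-sum of $C$. They are holomorphic and bounded for $u\in\Omega$ with $\arg u$ near $\Delta_\nu$ and for $|\eta|<\varrho\exp(-|u|^{\kappa'})$, where $\varrho>0$ and $\kappa'<\kappa$.
\end{lemma}

\begin{proof}
Collect the exponentials of all the division points in one list $q$. We treat its entries as formal variables at first, and write $q^\gamma=\e^{-\omega(\gamma)w}$ for their actual values. For $\phi$ interior to $I_k$, let $\mathscr C(\phi)$ be the semigroup of multi-indices $\gamma\ne0$ with
\[
\Re\omega(\gamma)-\Im\omega(\gamma)\tan k(\phi-\theta)\ge2\delta|\gamma| .
\]
This inequality says that $|q^\gamma|\le\e^{-2\delta|\gamma|\Re w}$ in the direction $\phi$. Choose $\delta>0$ so that the Taylor series of each $f_\nu$ in $q$ is supported in $\mathscr C(\phi_\nu)$. By \eqref{nonsing}, $\mathscr C(\phi)$ is the disjoint union of the semigroups $\mathscr C^+(\phi)$, where $\Im\omega(\gamma)<0$, and $\mathscr C^-(\phi)$, where $\Im\omega(\gamma)>0$. The first increases with $\phi$, and the second decreases.

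Put $\varepsilon=\exp(-|u|^{\kappa'})$, with $\kappa'<\kappa$ close to $\kappa$. Admissibility gives $|f_\nu|\le1$ for $|\eta|,|q|\le\varepsilon$ and all $\arg u$ near $I_k$. For a series $f=\sum_\gamma f_\gamma(\eta,u)q^\gamma$, put
\[
\|f\|_\varrho=\sum_\gamma\varepsilon^{3|\gamma|}\sup_{|\eta|\le\varrho\varepsilon}|f_\gamma(\eta,u)|.
\]
Say that $\id+f$ is \emph{near the identity} if $\|f\|_\varrho=O(\varepsilon^2)$ for some constant $\varrho>0$. By Cauchy's inequalities, the $F_\nu$ are near the identity.

For such an $f$, Taylor's formula and Cauchy's inequalities show that $\chi\mapsto f\circ(\id+\chi)$ maps a suitable ball $\|\chi\|_{\varrho/2}\le K\varepsilon^2$ into itself, with Lipschitz constant $O(\varepsilon)$. It follows that the maps near the identity with support in a given semigroup form a group. Suppose that $f$ is supported in $\mathscr C(\phi)$, and let $\pi_-$ retain the terms in $\mathscr C^-(\phi)$. As $\pi_-$ does not increase the norm, the equation
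\[
\chi=-\pi_-\big(f\circ(\id+\chi)\big)
\]
has a solution in the ball. Then $(\id+f)\circ(\id+\chi)$ is supported in $\mathscr C^+(\phi)$. Thus $\id+f=F^+\circ F^-$, with $F^\pm$ near the identity and supported in $\mathscr C^\pm(\phi)$. In these operations each coefficient is determined by a finite recursion, so it is holomorphic in $(\eta,u)$.

Starting from $F_0^+=\id$, factorise successively
\[
F_\nu\circ F_{\nu-1}^+=F_\nu^+\circ F_\nu^-,\qquad F^\pm_\nu\text{ supported in }\mathscr C^\pm(\phi_\nu).
\]
This is possible because $\mathscr C^+(\phi_{\nu-1})\subset\mathscr C(\phi_\nu)$. Put
\[
\Theta_\nu=F_N^-\circ\dots\circ F_{\nu+1}^-\circ(F_\nu^+)^{-1}.
\]
Then $\Theta_\nu\circ F_\nu=\Theta_{\nu-1}$. By the monotonicity of $\mathscr C^\pm$, the series $\Theta_\nu$ is supported in $\mathscr C(\phi)$ for every $\phi\in\Delta_\nu$ interior to $I_k$. Since $\omega(\gamma)=O(|\gamma|)$, its monomials satisfy $|q^\gamma|\le\e^{-\delta|\gamma|\Re w}$ slightly beyond the division points as well.

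On the domain $\Omega$ given by $\Re w>|u|^\kappa$, we have $\e^{-\delta\Re w/2}\le\varepsilon^3$. The series therefore converge at the actual values of $q$, and the terms of degree at least $M$ contribute $O(\e^{-M\delta\Re w/2})$. By \eqref{glue2}, $g$ has jumps of class $\m_{k'}$. The case $M=1$ gives property (a).

For (b), let $f_T$ be the cochain obtained by truncating the $\Theta_\nu$ at a large degree $M$. The division points are interior to $I_k$, so the jumps of $f_T$, and its difference from $g$ on the central ray, are $O(\e^{-T|w|})$. The finitely many monomials retained in $\Theta_N$ have $\Im\omega(\gamma)<0$, and hence decay exponentially near the upper endpoint of $I_k$. Likewise, those retained in $\Theta_0$ decay near the lower endpoint. Thus $f_T$ represents $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Near $\phi_0$, the entries of $R_U(x)^{-1}P_U(x)-\one$ are components of the negligible germ $C$. By Proposition \ref{prop:sums}(ii) and (iii), it suffices to prove that $C$ is summable. We use descending induction on the level. For $k=k_r$ this is Lemma \ref{birkhoff}. For $k<k_r$ we must show that the $k'$-germ $g$ is summable.

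Let $\phi\in I_{k'}\cap\Delta_\nu$, and let $V$ be a patch of the chart of $\Delta_\nu$. The induction hypothesis gives a $k'$-frame $P^*$ on $V$ whose values at the marked points are congruent, near $\phi$, to summable $k'$-germs. Write $P_V=P^*g^*$, where $g^*$ lies in the algebra $\mathcal G_V$ of level $k'$. Then \eqref{norm} is a linear system for the coordinates of $g^*$. Its determinant is a unit of $\O_{k'}$, because it arises from the system solved in Section \ref{charts} by multiplying the unknown by the unit $(P^0)^{-1}P^*$.

The coefficients of this system, and those which express $P_V(x)$ through its solution, are polynomials in the entries of $P^*$ and $R_V^{-1}$ and in the $E_{ij}(x,x_{ij})$. The entries of $R_V^{-1}$ are holomorphic and of class $\O_{k'}$ near $I_{k'}$. Each exponential is either of this kind or of class $\m_{k'}$ at $\phi$. By Cramer's rule, each component of $c_\nu$ is congruent modulo $\m_{k'}$, near $\phi$, to a quotient of two summable $k'$-germs whose denominator is a unit of $\O_{k'}$ at $\phi$.

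Divide $I_{k'}$ into finitely many closed intervals, each lying in one $\Delta_\nu$ and carrying such a representation. Let $y$ be the list of all the numerators and denominators. On each interval $g\equiv\Psi(y,u)$, where $\Psi$ is obtained by substituting the quotients in $C_\nu$ and then in $\Theta_\nu$. On a thin tube about $y$ the quotients stay negligible, so $\Psi$ is holomorphic and bounded.

At a division point inside $\Delta_\nu$, the difference of the two maps $\Psi$ is bounded by the differences of the two systems of quotients. At $\phi_\nu$, it is bounded by the errors in \eqref{glue}, since $\Theta_\nu\circ F_\nu=\Theta_{\nu-1}$. Both bounds hold up to a factor of order less than $k'$. After clearing denominators, they are bounds by polynomials as in Proposition \ref{prop:sums}(iii), whose values at $y$ are of class $\m_{k'}$. Hence $g$ is summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
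On the discs of $X_0$ we may take the $\lambda_J$ as the entries of $\Lambda$. Let $\Pi_J$ be the coordinate projection on the block $J$. By Lemma \ref{exps}(ii), for interior points $z',z''$ of a cell, the matrix
\begin{equation}\label{kernel}
P(z'')\,\Pi_J\,P(z')^{-1}
\end{equation}
is independent of the $k_1$-frame $P$ modulo $\m_{k_1}$. For $z'$ and $z''$ in a small disc, the basic frames give a cochain \eqref{kernel} which surrounds infinity in the $u^{1/p}$-plane. It has polynomial growth and jumps of class $\m_{k_1}$, uniformly in $z'$ and $z''$. By the Ramis--Sibuya theorem \cite{Balser}, such a cochain is the germ of a series of Gevrey order $1/k_1$. This series satisfies the equations which characterise $\widehat K_J(z'',u)$ with base point $z'$, and so equals it.

Let $(z,\theta)$ be non-singular. Subdivide a path from $z_0$ to $z$ finely by points of $\mathscr P$. By uniqueness, $\widehat K_J(z,u)$ is the product of the series belonging to consecutive points. By Proposition \ref{prop:main}, the germ of each factor agrees near $\theta$ with a summable germ. By Lemma \ref{watson}(i), it equals that germ. Hence $\widehat K_J(z,u)$ is summable.

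The groups $\Gamma_k(z)$ are countable, which proves (i). Their elements are the values of countably many locally defined holomorphic functions $\omega(z)$. The constant functions exclude countably many $\theta$. For each of the others, the set where $\Im(\omega(z)\e^{\im k\theta})=0$ is a countable union of real-analytic arcs. This proves (ii).

For (iii), let $K$ be the sum of $\widehat K_J(z_1,u)$, and let $P$ be a basic frame at $\theta$ on a cell about $z_1$. Then
\[
Y(z,u)=\sum_{J'}\exp\bigg(\int_{z_1}^z\lambda_{J'}\,\d t\bigg)P(z)\,\Pi_{J'}P(z_1)^{-1}K .
\]
The term $J'=J$ has the asserted expansion. For $J'\ne J$, let $l$ be the degree of $\lambda_{J'}-\lambda_J$, and let $\Pi$ be the projection on the $l$-block containing $J$. The cochain $P\Pi P^{-1}(z_1)$ formed with basic frames is the germ of a summable series $\widehat\Pi$, and $\widehat\Pi\widehat K_J=\widehat K_J$ at $z_1$. Its jumps are of class $\m_l$, so it is its own sum at the levels below $l$. By property (a) at the remaining levels, the sum of $\widehat\Pi$ is congruent to it modulo $\m_l$ at $\theta$. Hence $K\equiv P\Pi P^{-1}(z_1)K$, and $\Pi_{J'}P(z_1)^{-1}K\in\m_l$. The term $J'$ is therefore exponentially small relative to $\exp\int_{z_1}^z\lambda_J\,\d t$ when $z$ is near $z_1$.
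\end{proof}

\section{An application and a counterexample}\label{appl}

In this section we prove the two parts of Theorem \ref{thm2}.

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(i)}]
Let $\Sigma$ consist of $0$ and the zeros of $Q$ in $\K$, and put $\mu=Q^{1/n}$. On each piece $\mu$ is a monomial times a unit. The vector $(\mu^{-i}\psi^{(i)})_{0\le i<n}$ satisfies a system in $s$ whose matrix is $\mu\,\d z/\d s$ times a cyclic permutation matrix, plus a regular matrix. A constant transformation diagonalises the permutation, and its eigenvalues are distinct. Insert a scale in each annulus within which the degree of $\mu\,\d z/\d s$ passes through zero. The decomposition is then adapted, and each non-zero $\lambda_{ij}$ is a constant multiple of $\mu\,\d z/\d s$.

On an annulus about $a$ we have $Q\sim cu^\alpha(z-a)^\nu$, where $\nu\ge0$ is the number of zeros enclosed. Hence $\lambda_{ij}$ contains the factor $(z-a)^{1+\nu/n}$, whose exponent is not zero.
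\end{proof}

Here $k_1=\frac1n\deg_uQ$, and the levels are those of the numbers
\[
\varrho_v+\tfrac1n\deg_uQ(a_v+u^{\varrho_v}x,u)
\]
which are at least $k_1$. For $\psi''=(u^2z-z^2)\psi$, the scales $z$ and $z/u^2$ give the levels $1$ and $4$. These are the levels found for this equation in \cite{ST,Takei}.

In \eqref{gamma}, by contrast, the two exponents differ by $1-u/z$. This is asymptotic to $-u/z$ on the neck $1\ll|z|\ll|u|$, so Condition \ref{cond} fails.

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(ii)}]
Let $\widehat\psi$ be the formal power series solution. The matrix $\widehat K_J$ with $\lambda_J=0$ has the columns $0$ and $(\widehat\psi,1)^{\mathsf T}$. The Borel transform of $\widehat\psi$ is
\[
\exp\big(z(1-\e^{-t})\big)=\sum_{m\ge0}a_m\e^{-mt},\qquad a_m=\e^z\frac{(-z)^m}{m!}.
\]
Put $\psi(u)=\sum_ma_m/(u+m)$. The Laplace integral truncated at any $t\in\mathbb C$ equals
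\[
\psi(u)-\sum_{m\ge0}\frac{a_m\e^{-(u+m)t}}{u+m}.
\]
For large $|t|$, these functions give representatives of the $1$-germ of $\widehat\psi$ with jumps $O(\e^{-T|u|})$.

Suppose that $\widehat\psi$ is summable. We may insert the level $1$, and the $1$-germ is its own sum at the lower levels. It therefore has a $(1,k')$-sum $g$ for some $k'>1$. By (b) and Lemma \ref{watson}(ii), $g-\psi=O(\e^{-T|u|})$ on the ray $\arg u=\theta$, for every $T$.

We use the notation of Lemma \ref{pl} and put $\alpha=\pi-\theta$. The poles of $\psi$ lie at points $\zeta_m=m\e^{\im\alpha}+O(m^\sigma)$, with residues $b_m=a_m\,\d\zeta/\d u$. Choose the line $\Re\zeta=R$ to avoid them. Subtract from $\e^{T\zeta}(g-\psi)$ its polar parts and the Cauchy integrals of its jumps. As in Lemma \ref{pl}, the difference is bounded in the half-plane. We may thus apply the residue theorem to $\zeta^{-2}\e^{T\zeta}(g-\psi)$, and obtain
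\begin{equation}\label{dirichlet}
\sum_{\Re\zeta_m>R}b_m\zeta_m^{-2}\e^{T\zeta_m}=O(\exp CT^b)\qquad(T\to+\infty).
\end{equation}

We show by Laplace's method that this is false. The $m$th term is $\e^{\chi(m)}$, where
\[
\chi(m)=m\log(-z)-\log\Gamma(m+1)+T\zeta_m+O(\log m)
\]
is smooth in $m$, and the error terms may be differentiated. The real part of $\chi$ is largest at a point $m_0$ which depends continuously on $T$. It satisfies $\log m_0=T\cos\alpha+O(1)$ and $\Re\chi(m_0)\sim m_0$. For $m\le\sqrt{m_0}$ we have $\Re\chi=o(m_0)$, and for larger $m$ we have $\chi''=-1/m+O(Tm^{\sigma-2})$.

Now $\Im\chi'(m_0)=T\sin\alpha+O(1)$, and $\sin\alpha\ne0$. Hence $\chi'(m_0)\in2\pi\im\mathbb Z$ for arbitrarily large $T$. For these $T$, the terms with $|m-m_0|\le\sqrt{m_0}\log m_0$ have the same argument up to $o(1)$, and the other terms contribute $o(\e^{\Re\chi(m_0)})$. The sum in \eqref{dirichlet} therefore has modulus $\exp((1+o(1))m_0)$. This is doubly exponential in $T$, a contradiction.
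\end{proof}

\section{Discussion}\label{disc}

We have shown that, under Condition \ref{cond}, the WKB solutions of a linear system with rational coefficients have canonical sums in all but countably many directions. The levels of summation can be read off from the exponents on finitely many scales. No restriction is needed on the rank, on the multiplicities of the characteristic roots, or on the Stokes geometry.

Three questions are not settled here. First, Definition \ref{def} asks for less than ordinary multisummability. We have not proved pointwise exponential bounds for the Borel transforms, nor that the singular directions are isolated in any particular case.

Secondly, the exceptional set defined by \eqref{nonsing} depends on auxiliary choices and is only an upper bound, although the sums do not depend on these choices. One would like to identify the true singular set with a spectral network of several levels, and to compute the jumps across it.

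Thirdly, Condition \ref{cond} is sufficient, and it cannot be omitted, but we do not claim that it is necessary for each individual equation. Its restriction on the ends may well be removable. The restriction on the necks is of a different nature. Crossing a neck with $\lambda_{ij}\sim cu^l$ produces an exponential of $u^l\log u$, like the level $1^+$ of difference equations, and Theorem \ref{thm2}(ii) shows that a different summation method would then be needed.

\appendix

\section{Adapted decompositions}\label{appA}

In this appendix we construct the decompositions used in Section \ref{intro}. The use of finitely many scales goes back to Iwano and Sibuya \cite{IS}, and there are related structure theorems over non-archimedean curves \cite{Kedlaya}. We give a direct proof of the statement that we need.

\begin{proposition}
Every system \eqref{sys} has an adapted decomposition.
\end{proposition}

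\begin{proof}
By the cyclic vector lemma, the system is equivalent over $\K(z)$ to an equation $L\psi=0$, with $L$ monic in $\partial=\d/\d z$. The \emph{symbol} of an operator is obtained by writing the coefficients on the left and treating $\partial$ as a commuting variable. We apply the following procedure to a monic operator $L$ of order $n$ whose coefficients are algebraic over $\K(z)$.
\begin{enumerate}[(1)]
\item Remove the coefficient of $\partial^{n-1}$ by a substitution $\partial\mapsto\partial+a$.
\item For each factorisation $p_1p_2$ of the new symbol into coprime monic factors of positive degree, start with $L_i=p_i(\partial)$ and repeat the following correction $n$ times. Write the symbol of $L-L_2L_1$ as $p_2e_1+e_2p_1$ with $\deg e_i<\deg p_i$, and add $e_i(\partial)$ to $L_i$.
\item Apply the procedure to $L_1$ and $L_2$.
\end{enumerate}
The procedure is finite. Call the sums of the successive shifts $a$ along a branch \emph{exponents}. Let $\mathcal F$ be the finite set of non-zero elements among the following: all coefficients and roots of the symbols which occur, the exponents and their differences, and the entries and determinant of the cyclic vector transformation.

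Let $\Sigma$ contain $0$ and the zeros and poles of the non-zero coefficients and the discriminants of the minimal polynomials of the elements of $\mathcal F$. On each piece, away from the coordinate axes, every $f\in\mathcal F$ is holomorphic and has finitely many branches, and $f^{\pm1}$ has polynomial growth. Hence $f$ is a monomial times a unit. Put $\tau=\d z/\d s$. On the circle $|x|=|u|^{-t}$, the degree of a monomial is an affine function of $t$. By inserting finitely many scales, we can thus arrange that $1$ and the monomials of the $\tau f$ are totally ordered on every piece.

Fix a piece, with ring of regular functions $\mathcal R$. Let $\mu$ be a monomial times a unit, with $1/(\tau\mu)\in\mathcal R$. Say that an operator has \emph{weight} $d$ if the coefficient of each $\partial^i$ lies in $\mu^{d-i}\mathcal R$. The derivation $\tau\partial$ preserves $\mathcal R$ and its monomial multiples. Consequently the product of operators of weights $d$ and $d'$ differs from the product of their symbols by $(\tau\mu)^{-1}$ times an operator of weight $d+d'$.

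We claim that if $L$ has weight $n$, there are monic operators $N_0=1,N_1,\dots,N_n=L$, with $N_i$ of order and weight $i$, and exponents $\ell_i$, such that
\begin{equation}\label{newton}
\partial N_i=N_{i+1}+\ell_iN_i+\sum_{j\le i}b_{ij}N_j,\qquad\tau^{i+1-j}b_{ij}\in\mathcal R\qquad(0\le i<n).
\end{equation}
We use induction on $n$. Step (1) preserves weights, because $a\in\mu\mathcal R$, and merely shifts the $\ell_i$. We may therefore suppose that the roots of the symbol have sum zero. They lie in $\mu\mathcal R$, and we may replace $\mu$ by the dominant one among these roots and $1/\tau$, since this only strengthens the claim. If $1/\tau$ is dominant, take $N_i=\partial^i$ for $i<n$ and $\ell_i=0$.

Otherwise $\mu$ is a root. Let $p_1$ collect the roots whose quotient by $\mu$ has constant term $1$, and let $p_2$ collect the others. Both factors have positive degree, and after the variable is scaled by $\mu$ their resultant is a unit. Initially $L-L_2L_1$ has order less than $n$ and is $(\tau\mu)^{-1}$ times an operator of weight $n$. Each correction in (2) gains another factor $(\tau\mu)^{-1}$.

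Apply the induction hypothesis to the final $L_1$ and $L_2$. For $i<n$, let the $N_i$ be the operators belonging to $L_1$, followed by those belonging to $L_2$ multiplied on the right by $L_1$. Only the last relation \eqref{newton} is affected by the remainder $L-L_2L_1$. The coefficient of $N_j$ in this remainder lies in $(\tau\mu)^{-n}\mu^{n-j}\mathcal R\subset\tau^{j-n}\mathcal R$, which proves the claim.

By \eqref{newton}, the vector $(\tau^iN_i\psi)_{0\le i<n}$ satisfies \eqref{form} with diagonal entries $\tau\ell_i$. The transformation from $(\partial^i\psi)$ is triangular with monomial diagonal entries, up to sign. It remains to absorb into $B$ those differences $\tau(\ell_i-\ell_j)$ which are regular.
\end{proof}

\section{Continuation of Stokes bases}\label{appB}

This appendix contains the algebraic fact used for strips in Section \ref{frames}. It rests on the classical splitting of a Stokes filtration over half a period \cite{BJL,Malgrange}, which we need over an arbitrary ring.

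Consider exponents $\lambda_i$ on an annulus, and retain the largest few monomials of their differences, all with $m\ne0$. For the pairs with these monomials, define $i\prec j$ at $(\phi,\vartheta)\in\mathbb R^2$ by \eqref{order}. Let $\mathcal Q$ be a sheaf of commutative rings on $\mathbb R$, and $\mathcal E$ a sheaf of $\mathcal Q$-modules. Let $\mathcal N(\phi,\vartheta)$ be the group of matrices $\gamma$ over the stalk $\mathcal Q_\phi$ such that $\gamma-\one$ is supported on the pairs $i\prec j$.

\begin{proposition}\label{stokes}
Suppose that $\mathbb R^2$ is covered by open rectangles, each carrying a basis $S$ of $\mathcal E$ over its $\phi$-interval. Suppose that at each point any two of these bases differ by a right factor in $\mathcal N(\phi,\vartheta)$. Let $\phi_0\in\mathbb R$, and let $\Delta$ be a closed interval shorter than every $\pi/|m|$. Then $\mathcal E$ has a basis $S^*$ over $\mathbb R$ such that $S^*\in S\,\mathcal N(\phi_0,\vartheta)$ for all $\vartheta\in\Delta$.
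\end{proposition}

\begin{proof}
We use induction on the number of monomials. If there are none, the given bases agree and form a global basis.

Otherwise let $u^lx^m$ be the largest monomial, and group the indices into classes within which the differences are smaller. The order between the classes depends only on $\tau=l\phi+m\vartheta$, and it is total outside a discrete set of values of $\tau$. For any other value, the initial classes of $S$ span a flag which does not depend on $S$. A line $\tau=\mathrm{const}$ projects bijectively onto the $\phi$-axis, so this is a flag $F(\tau)$ of $\mathcal E$ over all of $\mathbb R$. It is locally constant in $\tau$.

On an interval $[\tau_0,\tau_0+\pi]$ with non-exceptional endpoints, each pair of classes changes order exactly once. We claim that in each stalk the flags on this interval have a common adapted basis. Suppose that $S$ is adapted to all the flags before some exceptional value. One of the given bases, say $S_1$, is adapted to the flags on both sides of that value. After a change of basis within the classes, $S_1=S\gamma$ with $\gamma$ unipotent for the earlier order. Factorise $\gamma=\gamma'\gamma''$, where $\gamma'$ involves only the pairs reversed at this value and $\gamma''$ only the others. Then $S\gamma'$ is adapted to the next flag. It is still adapted to the earlier ones, because the pairs in $\gamma'$ have not been reversed before. This proves the claim.

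The summand spanned by a class in the common basis is the intersection of the corresponding members of $F(\tau_0)$ and $F(\tau_0+\pi)$. These summands therefore give a direct decomposition of $\mathcal E$ over all of $\mathbb R$.

Choose $\tau_0$ so that $\tau_0<\tau<\tau_0+\pi$ on $\{\phi_0\}\times\Delta$, and form these decompositions on all the intervals $[\tau_0+\nu\pi,\tau_0+(\nu+1)\pi]$, $\nu\in\mathbb Z$. Identify the summands of a given class on adjacent intervals through the graded quotient of the flag at their common endpoint. Projecting the vectors of that class in each $S$, we obtain local bases of the summand belonging to $\nu=0$. They satisfy the hypothesis of the proposition with fewer monomials. The induction hypothesis provides a global basis of each summand, and the union of these bases is the required $S^*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKT} T. Aoki, T. Kawai, Y. Takei, New turning points in the exact WKB analysis for higher-order ordinary differential equations, in: \emph{Analyse alg\'ebrique des perturbations singuli\`eres I}, Hermann, Paris, 1994, 69--84.

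\bibitem{Balser} W. Balser, \emph{Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations}, Springer, New York, 2000.

\bibitem{BBRS} W. Balser, B. L. J. Braaksma, J.-P. Ramis, Y. Sibuya, Multisummability of formal power series solutions of linear ordinary differential equations, \emph{Asymptotic Anal.} \textbf{5} (1991), 27--45.

\bibitem{BJL} W. Balser, W. B. Jurkat, D. A. Lutz, A general theory of invariants for meromorphic differential equations II, \emph{Funkcial. Ekvac.} \textbf{22} (1979), 257--283.

\bibitem{BM} W. Balser, J. Mozo-Fern\'andez, Multisummability of formal solutions of singular perturbation problems, \emph{J. Differential Equations} \textbf{183} (2002), 526--545.

\bibitem{BNR} H. L. Berk, W. M. Nevins, K. V. Roberts, New Stokes' line in WKB theory, \emph{J. Math. Phys.} \textbf{23} (1982), 988--1002.

\bibitem{Braaksma} B. L. J. Braaksma, Multisummability of formal power series solutions of nonlinear meromorphic differential equations, \emph{Ann. Inst. Fourier} \textbf{42} (1992), 517--540.

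\bibitem{DLS} T. M. Dunster, D. A. Lutz, R. Sch\"afke, Convergent Liouville--Green expansions for second-order linear differential equations, with an application to Bessel functions, \emph{Proc. Roy. Soc. London Ser. A} \textbf{440} (1993), 37--54.

\bibitem{Ecalle} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, Paris, 1992.

\bibitem{GMN} D. Gaiotto, G. W. Moore, A. Neitzke, Spectral networks, \emph{Ann. Henri Poincar\'e} \textbf{14} (2013), 1643--1731.

\bibitem{Ilyashenko} Yu. S. Ilyashenko, \emph{Finiteness Theorems for Limit Cycles}, Amer. Math. Soc., Providence, 1991.

\bibitem{IS} M. Iwano, Y. Sibuya, Reduction of the order of a linear ordinary differential equation containing a small parameter, \emph{K\=odai Math. Sem. Rep.} \textbf{15} (1963), 1--28.

\bibitem{Kedlaya} K. S. Kedlaya, Local and global structure of connections on nonarchimedean curves, \emph{Compos. Math.} \textbf{151} (2015), 1096--1156.

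\bibitem{KS} M. Kontsevich, Y. Soibelman, Analyticity and resurgence in wall-crossing formulas, arXiv:2005.10651.

\bibitem{KM} M. Ksi\c{a}\.zkiewicz, S. Michalik, Summability of formal solutions of some singular perturbations problems in differential and moment differential equations, arXiv:2607.01532.

\bibitem{Kuwagaki} T. Kuwagaki, On the generic existence of WKB spectral networks/Stokes graphs, arXiv:2408.05399.

\bibitem{Levin} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, revised ed., Amer. Math. Soc., Providence, 1980.

\bibitem{Malgrange} B. Malgrange, La classification des connexions irr\'eguli\`eres \`a une variable, in: \emph{Math\'ematique et physique}, Progr. Math. 37, Birkh\"auser, Boston, 1983, 381--399.

\bibitem{MR} B. Malgrange, J.-P. Ramis, Fonctions multisommables, \emph{Ann. Inst. Fourier} \textbf{42} (1992), 353--368.

\bibitem{Nemes21} G. Nemes, On the Borel summability of WKB solutions of certain Schr\"odinger-type differential equations, \emph{J. Approx. Theory} \textbf{265} (2021), 105562.

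\bibitem{Nemes} G. Nemes, On the Borel summability of formal solutions of certain higher-order linear ordinary differential equations, arXiv:2312.14449.

\bibitem{Nik23} N. Nikolaev, Existence and uniqueness of exact WKB solutions for second-order singularly perturbed linear ODEs, arXiv:2106.10248.

\bibitem{Nik22} N. Nikolaev, Borel summability for nonlinear differential systems on characteristic domains, arXiv:2201.04526.

\bibitem{Nik24} N. Nikolaev, Geometry and resurgence of WKB solutions of Schr\"odinger equations, arXiv:2410.17224.

\bibitem{RS} J.-P. Ramis, Y. Sibuya, A new proof of multisummability of formal solutions of non linear meromorphic differential equations, \emph{Ann. Inst. Fourier} \textbf{44} (1994), 811--848.

\bibitem{ST} K. Suzuki, Y. Takei, Exact WKB analysis and multisummability: a case study, \emph{RIMS K\^oky\^uroku} \textbf{1861} (2013).

\bibitem{Takei} Y. Takei, On the multisummability of WKB solutions of certain singularly perturbed linear ordinary differential equations, \emph{Opuscula Math.} \textbf{35} (2015), 775--802.

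\bibitem{Voros} A. Voros, The return of the quartic oscillator. The complex WKB method, \emph{Ann. Inst. H. Poincar\'e Sect. A} \textbf{39} (1983), 211--338.

\bibitem{Wasow} W. Wasow, \emph{Linear Turning Point Theory}, Springer, New York, 1985.

\end{thebibliography}

\end{document}
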